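\documentclass{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\let\sminus\smallsetminus
\let\ge\geqslant
\let\le\leqslant
\let\eps\varepsilon
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\Cp#1{\mathbb P^{#1}}
\def\fpr{\operatorname{fpr}}
\def\Sing{\operatorname{Sing}}
\def\orb{\pi_1^{\mathrm{orb}}}

\begin{document}

\title{Schur's problem for the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study endomorphisms of~$\Cp2$ over a number field that are bijective
modulo infinitely many primes. We prove that every such map is a
composition of maps of bounded degree and of maps which, after a base
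change of bounded degree, become birational to isogenies of semi-abelian
surfaces. The same holds for finite morphisms from any surface of Fano
type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and principal results}
Let $K\subset\C$ be a number field. A \emph{covering} is a finite
surjective $K$-morphism $f\colon X\to Y$ of normal, geometrically
irreducible projective varieties. We call it a \emph{Schur covering} if,
for infinitely many primes of~$K$, its reduction is bijective on the
points over the residue field.

Schur's problem asks for a description of these maps. Fried
\cite{Fried70} proved Schur's conjecture that a polynomial with this
property is a composition of linear maps, powers, and Dickson
polynomials. Rational functions were treated by Fried~\cite{Fried78} in
prime degree and by Guralnick, M\"uller, and Saxl~\cite{GMS} in general.
Apart from finitely many degrees, an indecomposable Schur covering
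$\Cp1\to\Cp1$ is a quotient of an isogeny of~$\C^*$ or of an elliptic
curve.

The problem in several variables was taken up by Lidl and
Wells~\cite{LW}. Their conjectural list, built from generalized Chebyshev
polynomials, is incomplete: the folding polynomials of other root systems
provide further examples, see~\cite{Kucuk}. The Galois theoretic
foundations are available in any dimension, see \cite{Fried05}
and~\cite{GTZ}, but, as far as we know, no counterpart of the
classification of~\cite{GMS} has been obtained in dimension greater than
one. We give one for surfaces.

A normal projective surface~$X$ is of \emph{Fano type} if there is a big
effective $\Q$-divisor~$B$ such that $(X,B)$ is klt and $K_X+B\sim_\Q0$.
Del Pezzo surfaces and projective toric surfaces are examples. We say
that a covering of surfaces $f\colon X\to Y$ \emph{comes from an isogeny}
if there are a complex semi-abelian surface~$W$, a finite subgroup
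$V\subset W$, and a dominant rational map $W/V\dashrightarrow Y_\C$ of
degree at most $43200$ such that the base change of~$f$ is birational to
$W\to W/V$.

\begin{theorem}\label{th.main}
There is an absolute constant~$N_0$ with the following property. Let
$f\colon X\to Y$ be a Schur covering, where $X$ is~$\Cp2$ or any other
surface of Fano type. Then $f$ is a composition of coverings each of
which either
\begin{enumerate}
\item has degree at most~$N_0$, or
\item has degree~$p^r$, with $p$ prime and $r\le4$, has geometric
monodromy group $\F_p^r\rtimes G_0$ with $|G_0|\le7200$, and comes from an
isogeny.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{proof.main}.

\begin{remark}
Power maps and folding polynomials give factors of the second kind. The
intermediate surfaces need not be planes: the map $(x^p:y^p:z^p)$ factors
through $\mathbb P(1,1,p)$. The constant~$N_0$ does not depend on~$K$
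or~$X$. We do not compute it, nor do we list the factors of degree at
most~$N_0$.
\end{remark}

\subsection{Contents of the paper}
Section~\ref{S.group} reduces the problem to coverings with a primitive
arithmetic monodromy group, whose socle is a power of a simple group~$T$,
and estimates the numbers of fixed points of its elements. This use of
fixed points goes back to Guralnick and Thompson~\cite{GT}. As
in~\cite{GMS}, we rely on the classification of finite simple groups.

For curves, the next step would be the Riemann--Hurwitz formula. In
Section~\ref{S.branch} we replace it with a Calabi--Yau boundary on~$Y$,
to which we apply the theorems of Hacon, McKernan, and Xu~\cite{HMX} and
of Gachet, Liu, and Moraga~\cite{GLM}. This is enough when $T$ is large.

The main difficulty is the case of a small~$T$, since an inertia
generator may then fix a positive proportion of the sheets. In
Section~\ref{S.proof} we show that such coverings have bounded degree,
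see Theorem~\ref{th.bounded}. For this, we pass to a birational model on
which the branch curve has bounded topology and find a small normal
subgroup in the monodromy group. Theorem~\ref{th.main} then follows from
the classification of surfaces.

\section{The monodromy group}\label{S.group}

\subsection{Statements}
Let $f\colon X\to Y$ be a covering of degree $N>1$. The Galois group~$A$
of the normal closure of $K(X)/K(Y)$ acts on the set~$\Omega$ of the $N$
sheets. The geometric monodromy group~$G$ is a transitive normal subgroup
of~$A$. Consider the following condition:
\begin{equation}\label{E}
\text{for some $\sigma\in A$, each element of $\sigma G$ fixes exactly
one point of~$\Omega$.}
\end{equation}
The first statement is well known, see \cite{FGS} and~\cite{GTZ}.

\begin{proposition}\label{prop.split}
A Schur covering of degree $N>1$ is a composition of coverings that
satisfy~\eqref{E} and have primitive~$A$.
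\end{proposition}

Now let $A$ be any primitive permutation group on a set~$\Omega$ of
size~$N$. Its socle~$\Sigma$ is a power of a simple group~$T$, possibly
abelian. For $g\in A$, let $\fpr(g)$ be the proportion of points fixed
by~$g$. We define the \emph{support} $s(g)$ as follows. If
$\Sigma=\F_p^r$, then $g$ is an affine map with a linear part~$g_0$, and
$s(g)$ is the rank of $g_0-1$. Otherwise, $s(g)$ is the number of simple
factors of~$\Sigma$ not centralized by~$g$. In both cases
$s(gh)\le s(g)+s(h)$, and $s(g)$ depends only on the conjugacy class of
the subgroup~$\langle g\rangle$.

\begin{proposition}\label{prop.large}
For each $\eps>0$ there is a number~$b$ such that, if $A$ is primitive,
\eqref{E} holds, and $|T|>b$, then $\fpr(g)\le\eps$ for all $g\ne1$.
\end{proposition}

\begin{proposition}\label{prop.small}
For each~$b$ there is a rational number $c\in(0,1/2]$ such that the
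following holds for all primitive groups~$A$ with $|T|\le b$.
\begin{enumerate}
\item If $g\ne1$, then $\fpr(g)\le1-c$ and $\fpr(g)\le(1-c)^{s(g)/7}$.
\item The order of a subgroup generated by $k$ elements of support at
most~$C$ is bounded in terms of $b$, $k$, $C$.
\item Let $H\ne1$ be a normal subgroup of~$A$ generated by $k$ elements.
If $H$ has a nilpotent normal subgroup of index at most~$C$, or a
nontrivial normal subgroup of order at most~$C$, then $N$ is bounded in
terms of $b$, $k$, $C$.
\end{enumerate}
\end{proposition}

These statements are proved in Sections~\ref{proof.split},
\ref{proof.large}, and~\ref{proof.small}.

\subsection{Proof of Proposition~\ref{prop.split}}\label{proof.split}
Take a large prime modulo which $f$ is bijective, and let $\sigma G$ be
its Frobenius coset. By the Chebotarev theorem for varieties over finite
fields, each element of~$\sigma G$ is a Frobenius element at an
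unramified rational point of the reduction of~$Y$. Its fixed points
correspond to the rational points of the fiber. This gives~\eqref{E}.

Suppose that $f$ factors as $X\to Z\to Y$, so that the sheets of $Z\to Y$
are blocks of~$\Omega$. Each element of~$\sigma G$ fixes a block. Since
$G$ is transitive on the blocks, the average number of fixed blocks
over~$\sigma G$ is one. Hence, each element fixes exactly one block, and
this block contains its fixed point. It follows that both $Z\to Y$ and
$X\to Z$ satisfy~\eqref{E}; for the latter, one intersects~$\sigma G$
with the stabilizer of a block. It remains to normalize~$Y$ in a maximal
chain of fields between $K(Y)$ and~$K(X)$.
\qed

\subsection{Counting fixed points}\label{s.count}
Let $T$ be nonabelian, $\Sigma=\prod T_i$, and let $g\ne1$ fix a
point~$x$. By the O'Nan--Scott theorem, see~\cite{LPS}, the centralizer
of~$\Sigma$ in~$A$ is trivial and one of the following holds.
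\begin{enumerate}
\item[(a)] The stabilizer $\Sigma_x$ is trivial. In this case put
$M_i=1$.
\item[(b)] $\Sigma_x=\prod M_i$, where $1\ne M_i\ne T_i$. Then $\Sigma$ is
the only minimal normal subgroup of~$A$, one has $\Omega=\Lambda^m$, and
$A\subset L\wr S_m$, where $L$ is an almost simple group with socle~$T$
acting primitively on~$\Lambda$.
\item[(c)] The indices are partitioned into blocks of size at least two,
and $\Sigma_x$ is a product of full diagonal subgroups, one for each
block.
\end{enumerate}
Let $\rho$ be the largest of the following numbers: the inverse indices
of the proper subgroups of~$T$; the proportions of elements of~$T$
inverted by an automorphism; and, in case~(b), the fixed point ratios of
the nontrivial elements of~$L$ on~$\Lambda$. Note that
$\rho\le1-1/|T|$.

\begin{lemma}\label{lem.rho}
One has $\fpr(g)\le\rho^{\lceil s(g)/7\rceil}\le\rho$.
\end{lemma}

\begin{proof}
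In case~(c), choose a permutation $i\mapsto i'$ that preserves each block
and has no fixed points. In the other cases put $i'=i$. The element~$g$
permutes the indices, and each triple $\{i,gi,i'\}$ meets at most six
others. Hence, there is a set~$J$ of at least $s(g)/7$ indices such that
$g$ does not centralize~$T_i$ for $i\in J$ and the corresponding triples
are disjoint.

Let $u=(u_i)\in\prod_{i\in J}T_i$ and $w=u^{-1}gug^{-1}$. The point~$ux$
is fixed by~$g$ if and only if $w\in\Sigma_x$. For $i\in J$, one has
$w_i=u_i^{-1}$ if $gi\ne i$ and $w_i=u_i^{-1}gu_ig^{-1}$ if $gi=i$. In
cases (a) and~(b), the condition $w_i\in M_i$ holds for a proportion at
most~$\rho$ of the elements~$u_i$.

In case~(c), the component~$w_{i'}$ must be the image of~$w_i$ under a
given isomorphism. It equals $gu_ig^{-1}$ if $i'=gi$, and it is trivial
otherwise. Thus, $u_i$ must be inverted by a given automorphism, or be
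trivial, or commute with~$g$. Again, the proportion is at most~$\rho$.

These conditions are independent, so $g$ fixes a proportion at most
$\rho^{|J|}$ of the orbit of~$x$ under $\prod_{i\in J}T_i$. The set~$J$
does not depend on~$x$, and the same estimate holds for every orbit that
contains a fixed point.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.large}}\label{proof.large}
If $T=\F_p$, then $\fpr(g)\le1/p$. Otherwise, it suffices to show that
$\rho\to0$ as $|T|\to\infty$. A simple group with a proper subgroup of
index~$n$ has order at most~$n!$, so these indices tend to infinity. In
particular, the number~$h$ of conjugacy classes of~$T$ is $o(|T|)$. By
the Frobenius--Schur count, an automorphism inverts at most
$\sum_\chi\chi(1)\le\sqrt{h|T|}=o(|T|)$ elements, the sum running over the
irreducible characters.

It remains to consider the action of~$L$ on~$\Lambda$ in case~(b). Here
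$\Sigma\subset G$, so each element of $\sigma\Sigma$ has one fixed point.
For an element of $L\wr S_m$, the number of fixed points is the product,
over its cycles on the coordinates, of the numbers of points
of~$\Lambda$ fixed by the cycle products. Therefore, there is $\tau\in L$
such that each element of~$\tau T$ fixes exactly one point of~$\Lambda$.

This excludes the alternating groups of degree $n\ge7$. Indeed, $\tau T$
does not contain the identity, so it would contain a transposition. Its
only fixed point would be fixed by its centralizer $S_2\times S_{n-2}$.
Then $\Lambda$ would be the set of pairs, on which a transposition has
several fixed points.

Thus, we may assume that $T$ is of Lie type over~$\F_q$. We use three
known results.
\begin{itemize}
\item The fixed point ratios of nontrivial elements in primitive actions
of almost simple groups of Lie type over~$\F_q$ tend to zero uniformly as
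$q\to\infty$, see~\cite{LSaxl}.
\item If $T$ is classical of sufficiently large rank and a coset~$\tau T$
as above exists, then $\Lambda$ is not a subspace action. This is part of
the classification of the almost simple arithmetically exceptional groups
in~\cite{GMS}.
\item There is an absolute constant $\delta>0$ such that, in a primitive
non-subspace action of an almost simple classical group~$L$, one has
$\fpr(g)<|g^L|^{-\delta}$ for all~$g$ of prime order, see~\cite{LShalev}.
\end{itemize}
The first settles the case $q\to\infty$. If $q$ is bounded, then $T$ is
classical and its rank tends to infinity, and the other two apply.
\qed

\subsection{Proof of Proposition~\ref{prop.small}}\label{proof.small}
Statement~(1) follows from Lemma~\ref{lem.rho} if $T$ is nonabelian. In
the affine case, $\fpr(g)\le p^{-s(g)}$, and nontrivial translations have
no fixed points.

Consider a subgroup as in~(2). If $T$ is nonabelian, it centralizes all
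but at most $kC$ factors and acts faithfully on the product of the
remaining ones. In the affine case, write the generators as matrices
$1+E_j$ of size $r+1$, with $E_j$ of rank at most $C+1$. Every element of
the subgroup has the form $1+E$, where $E$ vanishes on
$\bigcap\ker E_j$ and takes values in $\sum\operatorname{im}E_j$. The
number of such~$E$ is bounded.

To prove~(3), recall that each nontrivial normal subgroup of~$A$ is
transitive. We may assume that $|H|$ is large, and we look for a regular
normal subgroup~$Z$ of~$A$ of bounded index in~$H$.

Under the first hypothesis, let $Z$ be the Fitting subgroup of~$H$. Its
center is abelian and transitive, hence regular and self-centralizing.
Thus, $Z$ is regular. Under the second hypothesis, let $Z$ be the
intersection of all subgroups of~$H$ of index at most~$C!$. It is
characteristic and of bounded index, hence transitive. It centralizes the
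product of all normal subgroups of~$H$ of order at most~$C$. This product
is also transitive, so $Z$ is regular.

A regular normal subgroup of~$A$ is minimal normal, so $Z\cong T^m$ for
some~$m$. Since its index in~$H$ is bounded, $Z$ has a bounded
number~$k'$ of generators. Then $m\le|T|^{k'}$, and $N=|T|^m$ is bounded.
\qed

\section{The branch curve}\label{S.branch}

\subsection{Log surfaces}
We follow the terminology of~\cite{KM}. Let $S$ be a normal projective
complex surface and $\Delta=\sum(1-1/m_j)D_j$, where the $D_j$ are
distinct prime divisors and $m_j\in\{1,2,\dots,\infty\}$. Put
$$
U=S\sminus\Bigl(\Sing S\cup\bigcup D_j\Bigr),\qquad\pi=\pi_1(U).
$$
Let $\mu_j\in\pi$ be a meridian of~$D_j$, and let $R\subset\pi$ be the
normal closure of the elements~$\mu_j^{m_j}$ with $m_j<\infty$. Then
$\orb(S,\Delta)=\pi/R$. We use the same notation for $S=\Cp1$.

\begin{theorem}[see~\cite{GLM}]\label{th.GLM}
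If $(S,\Delta)$ is a log canonical surface pair and $-(K_S+\Delta)$ is
semiample, then $\orb(S,\Delta)$ has a nilpotent normal subgroup of index
at most~$7200$.
\qed
\end{theorem}

In~\cite{GLM} this is stated for log Calabi--Yau pairs. One reduces to
that case by adding a general boundary with coefficients less than~$1/2$,
which does not change the group.

The next lemma is a familiar step in the theory of complements,
cf.~\cite{Birkar}.

\begin{lemma}\label{lem.ACC}
Let $I\subset[0,1]\cap\Q$ satisfy the descending chain condition. There
is a number $\eta(I)\in(0,1)$ with the following property. Let
$(S,\Theta)$ be a projective klt pair of dimension one or two with
$K_S+\Theta\sim_\Q0$, and let $\Gamma$ be a divisor with coefficients
in~$I$ such that $\Theta\ge(1-\eta(I))\Gamma$. Then $(S,\Gamma)$ is log
canonical. If, moreover, $-K_S$ is ample and $\Gamma$ is numerically a
multiple of~$K_S$, then $-(K_S+\Gamma)$ is nef.
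\end{lemma}

\begin{proof}
The log canonical threshold of~$\Gamma$ is at least $1-\eta(I)$. By
\cite[Theorem~1.1]{HMX}, these thresholds satisfy the ascending chain
condition. This gives the first assertion for small~$\eta(I)$.

If the second assertion failed for arbitrarily small~$\eta(I)$, we would
get a sequence of log canonical pairs $(S_i,t_i\Gamma_i)$ with
$K_{S_i}+t_i\Gamma_i\equiv0$, $\Gamma_i\ne0$, and $t_i$ strictly
increasing to~$1$. Their coefficients form an infinite set satisfying the
descending chain condition. By \cite[Theorem~1.5]{HMX}, such a set of
coefficients of numerically trivial log canonical pairs of bounded
dimension must be finite.
\end{proof}

\subsection{The boundary defined by a covering}
Let $f\colon X\to Y$ be a covering of surfaces. For a prime divisor~$D$
on a normal birational model of~$Y_\C$, let $g_D\in G$ be an inertia
generator and $e_D$ its order. Put
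\begin{equation}\label{eq.theta}
\theta_D=1-\frac{\#\{\text{orbits of $g_D$ on $\Omega$}\}}N
 =1-\frac1{e_D}\sum_{k=0}^{e_D-1}\fpr(g_D^k).
\end{equation}
The same formula is used for coverings of curves. The following
construction is due to Fujino and Gongyo~\cite{FG}.

\begin{lemma}\label{lem.Theta}
If $X$ is of Fano type, there is a big $\Q$-divisor~$\Theta$ on~$Y$,
defined over~$K$, such that $(Y,\Theta)$ is klt, $K_Y+\Theta\sim_\Q0$, and
$\Theta\ge\sum_{D\subset Y}\theta_DD$.
\end{lemma}

\begin{proof}
Let $B$ be a boundary as in the definition of Fano type. After averaging
its Galois conjugates, we may assume that it is defined over~$K$. Put
$\Theta=f_*(R_f+B)/N$, where $R_f$ is the ramification divisor. Since
$f_*R_f/N=\sum\theta_DD$, only the klt property needs proof. On the
Galois closure of~$f$, the crepant pull-back of $(Y,\Theta)$ is the
average of the $G$-translates of the crepant pull-back of $(X,B)$, and
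discrepancies depend affinely on the boundary.
\end{proof}

\subsection{A finitely generated normal subgroup}
In general, the subgroup~$R$ is not finitely generated. We will use the
following substitute.

\begin{lemma}\label{lem.pencil}
Assume that $-(K_S+\Delta)$ is ample and that $(S,\Delta+B)$ is log
canonical for an effective ample $\Q$-divisor~$B$ supported on
$\bigcup D_j$. Then $R$ contains a finitely generated subgroup~$P$ that is
normal in~$\pi$ and contains $\mu_j^{m_j}$ for some component~$D_j$
of~$B$.
\end{lemma}

\begin{proof}
Note that $m_j<\infty$ for the components of~$B$. If $\pi/R$ is finite,
take $P=R$. Otherwise, by Theorem~\ref{th.GLM}, there is a normal
subgroup $\pi'\supset R$ of finite index in~$\pi$ such that $\pi'/R$ maps
onto~$\Z$. Let $S'\to S$ be the corresponding finite morphism. Denote by
$K_{S'}+\Delta'$ and~$B'$ the pull-backs of $K_S+\Delta$ and~$B$. A curve
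over~$D_j$ with ramification index~$k_j$ has coefficient $1-k_j/m_j$
in~$\Delta'$, and $k_j$ divides~$m_j$ if the latter is finite. The pair
$(S',\Delta'+B')$ is log canonical.

Let $E=\lfloor\Delta'\rfloor$. The meridians of the curves outside~$E$
have finite order in $\pi'/R$. Hence, the surface
$S'\sminus(\Sing S'\cup E)$ has positive first Betti number. This gives
a pencil on~$S'$ in one of two ways.

If a resolution of~$S'$ is irregular, it is ruled over a curve of
positive genus, since $-K_{S'}$ is big. Over a base point of this pencil
on~$S'$ there is an exceptional curve of positive genus. Such a point is
a simple elliptic singularity, and its minimal resolution removes the
indeterminacy.

Otherwise, there is a nonconstant rational function~$u$ whose divisor is
supported on~$E$. A point of indeterminacy of~$u$ lies on two components
of~$E$. By the classification of log canonical surface pairs, see
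\cite[Section~4.1]{KM}, the pair $(S',E)$ is analytically toric there.
The function~$u$ is a monomial times a unit, and a toric blow-up removes
the indeterminacy.

In both cases, the base points are resolved by extracting divisors of
discrepancy~$-1$ with respect to $(S',\Delta')$. In particular, they do
not lie on~$B'$. Let $F$ be a connected component of a general fiber, and
let $F^\circ\subset F$ be the part lying over~$U$. The image~$P_0$ of
$\pi_1(F^\circ)$ in~$\pi'$ is finitely generated. It is normal in~$\pi'$,
because over a dense open subset of the base of the Stein factorization
the curves~$F^\circ$ form a locally trivial fibration.

Make $F$ an orbifold by assigning the order $m_j/k_j$ to its points
over~$D_j$ and the order~$\infty$ to its points on the extracted
divisors. By adjunction, its orbifold canonical degree is
$(K_{S'}+\Delta')\cdot F<0$. Hence, its orbifold fundamental group is
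finite, and $P_0\cap R$ has finite index in~$P_0$. Thus, $P_0\cap R$ is
finitely generated and normal in~$\pi'$.

Since $B'$ is ample and avoids the base points, one of its components is
horizontal. Therefore, $P_0\cap R$ contains a conjugate of~$\mu_j^{m_j}$
for some component~$D_j$ of~$B$. We take for~$P$ the product of the
finitely many conjugates of $P_0\cap R$ in~$\pi$.
\end{proof}

\section{Indecomposable coverings}\label{S.proof}

\subsection{Statements}
In this section, $f\colon X\to Y$ is a covering of surfaces, $X$ is of
Fano type, and $A$ is primitive. As before, the socle of~$A$ is a power
of~$T$.

\begin{theorem}\label{th.bounded}
If $|T|\le b$, then the degree of~$f$ is bounded in terms of~$b$.
\end{theorem}

\begin{theorem}\label{th.isogeny}
There is an absolute constant~$b_0$ such that, if $|T|>b_0$ and
\eqref{E} holds, then $f$ is as in Theorem~\ref{th.main}\textup{(2)}.
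\end{theorem}

Sections~\ref{s.limit}--\ref{proof.bounded} are devoted to
Theorem~\ref{th.bounded}. There we argue by contradiction and consider a
sequence of coverings, over varying number fields, with $|T|\le b$ and
$N\to\infty$. We omit the index and pass to subsequences freely. The word
`bounded' refers to this sequence.

Let $c$ be as in Proposition~\ref{prop.small}, and put
$$
I=\{1\}\cup\Bigl\{1-\frac1m,\ 1-\frac{1-c/2}m\Bigm|m\ge1\Bigr\},
\qquad\eta=\frac12\eta(I).
$$
By~\eqref{eq.theta}, every branch divisor has $\theta_D\ge c/2$.

\subsection{The limit orbifold}\label{s.limit}
Suppose that a branch divisor~$D$ is chosen for each term of the
sequence, and let $g=g_D$ and $e=e_D$. By a diagonal argument, we may
assume that, for each $k\in\Z$, the support $s(g^k)$ either is bounded or
tends to infinity. The integers~$k$ of the first kind form a subgroup
of~$\Z$. Let $m\le\infty$ be its index. For all other~$k$, one has
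$\fpr(g^k)\to0$ by Proposition~\ref{prop.small}(1).

If $m<\infty$, the order of~$g^m$ is bounded by
Proposition~\ref{prop.small}(2). Hence, we may assume that $e$ is
constant; it is a multiple of~$m$. We call~$D$ \emph{special} if
$m<\infty$ and $e>m$. Put
$$
d=1-\frac{1-c/2}m\quad\text{if $D$ is special},\qquad
d=1-\frac1m\quad\text{otherwise}.
$$
Then $d\in I$ and $d>0$.

\begin{lemma}\label{lem.limit}
For all but finitely many terms,
$\min(\theta_D,1-\eta)\ge(1-\eta(I))d$.
\end{lemma}

\begin{proof}
It suffices to show that $\liminf\theta_D\ge d$. If $m=\infty$, then, for
each~$n$, the orbits of~$g$ of length at most~$n$ contain $o(N)$ points,
so $\theta_D\to1$. If $m<\infty$, the sum in~\eqref{eq.theta} is at most
$1+(e/m-1)(1-c)+o(1)$. This is $1+o(1)$ for $e=m$, and it is at most
$(e/m)(1-c/2)+o(1)$ for $e\ge2m$.
\end{proof}

Now suppose that the branch loci $\bigcup D_j$ have the same topological
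type for all terms, so that the monodromy groups are quotients of one
group~$\pi$. Define $m_j$ and~$d_j$ as above, and put
$$
\Delta=\sum(1-1/m_j)D_j,\qquad\Gamma=\sum d_jD_j=\Delta+B.
$$
The divisor~$B$ is effective, and its components are the special ones.
The subgroup $R\subset\pi$ has the following properties.
\begin{enumerate}
\item[(R1)] If $B=0$, the monodromy is trivial on~$R$.
\item[(R2)] The image of a fixed finitely generated subgroup of~$R$ has
bounded order.
\end{enumerate}
The first is clear. For the second, the subgroup lies in a group
generated by finitely many conjugates of the elements~$\mu_j^{m_j}$.
Their images have bounded support, and Proposition~\ref{prop.small}(2)
applies.

\subsection{Coverings of the line}

\begin{lemma}\label{lem.line}
It is impossible that, for each term, a nontrivial normal subgroup
$H\subset A$, acting on~$\Omega$, is the monodromy group of a covering
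of~$\Cp1_\C$ with $\sum_D\min(\theta_D,1-\eta)\le2$.
\end{lemma}

\begin{proof}
There are at most $4/c$ branch points, so we may assume that their number
is constant and use the notation of Section~\ref{s.limit}. By
Lemmas~\ref{lem.limit} and~\ref{lem.ACC}, one has $\deg\Gamma\le2$.

If $B\ne0$, then $\deg\Delta<2$ and $\pi/R$ is finite. Hence, $R$ is
finitely generated, and $|H|$ is bounded by~(R2). This is impossible, as
$H$ is transitive. If $B=0$, then $H$ is a quotient of the fixed group
$\pi/R$, which is spherical or Euclidean, hence virtually abelian. This
contradicts Proposition~\ref{prop.small}(3).
\end{proof}

\subsection{Proof of Theorem~\ref{th.bounded}}\label{proof.bounded}
We first change the model of~$Y$, by a procedure used in the theory of
complements, cf.~\cite{Birkar}. Let $\Theta$ be given by
Lemma~\ref{lem.Theta}. The exceptional divisors over~$Y$ with log
discrepancy less than~$\eta$ with respect to $(Y,\Theta)$ form a finite
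Galois invariant set. Extract exactly these divisors. The resulting
surface is defined over~$K$, is geometrically rational, and is
$\eta$-log canonical. Run the minimal model program for its canonical
divisor over~$K$. We obtain an $\eta$-log canonical Mori fiber
space~$S$.

Denote the crepant boundary on~$S$ again by~$\Theta$. The pair
$(S,\Theta)$ is klt, and $K_S+\Theta\sim_\Q0$. A prime divisor of~$S$
either comes from~$Y$ or has been extracted. Therefore,
\begin{equation}\label{eq.coeff}
\Theta\ge\sum_{D\subset S}\min(\theta_D,1-\eta)D.
\end{equation}

Assume first that $S\to Z$ is a conic bundle. The monodromy group~$H$
over a general fiber is the Galois group obtained by extending the
constants from~$K(Z)$ to its algebraic closure, so it is normal in~$A$.
Since $\Theta$ has degree~$2$ on the fiber, \eqref{eq.coeff} and
Lemma~\ref{lem.line} exclude the case $H\ne1$. If $H=1$, then $f$ is
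birationally the pull-back of a covering $Z'\to Z$ with the same
monodromy groups. The surface~$X_\C$ is rational, hence so are $Z'_\C$
and~$Z_\C$. The Riemann--Hurwitz formula gives $\sum\theta_D<2$ for this
covering, and Lemma~\ref{lem.line} applies with $H=G$.

Thus, we may assume that $-K_S$ is ample and that $S$ has Picard number
one over~$K$. By Alexeev's theorem~\cite{Alexeev}, the $\eta$-log
canonical del Pezzo surfaces form a bounded family. By~\eqref{eq.coeff},
each component of the branch curve has coefficient at least $c/2$ in
$\Theta\sim_\Q-K_S$. Hence, the degree of the branch curve is bounded as
well. An algebraic family has finitely many stratified topological types.
We may therefore identify, for all terms, the complement~$U$, the
components~$D_j$, their meridians, and their partition into Galois
orbits.

Now Section~\ref{s.limit} applies. By purity of the branch locus, each
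group~$G$ is a quotient of $\pi=\pi_1(U)$; in particular, it has a
bounded number of generators. Galois conjugate components have inertia
groups that are conjugate in~$A$. Hence, $\Delta$, $B$, and~$\Gamma$ are
Galois invariant, so they are numerically multiples of~$K_S$. Fix a
surface~$S$ far enough in the sequence. By~\eqref{eq.coeff} and
Lemmas~\ref{lem.limit} and~\ref{lem.ACC}, the pair $(S,\Delta+B)$ is log
canonical and $-(K_S+\Delta+B)$ is nef.

If $B=0$, then $-(K_S+\Delta)$ is ample or torsion. By~(R1) and
Theorem~\ref{th.GLM}, each group~$G$ has a nilpotent normal subgroup of
index at most~$7200$.

If $B\ne0$, then $B$ and $-(K_S+\Delta)$ are ample. Let $P$ be given by
Lemma~\ref{lem.pencil}. Its image in~$G$ is normal, and it has bounded
order by~(R2). It is nontrivial, since it contains $g_{D_j}^{m_j}$ for a
special component~$D_j$.

In both cases, $N$ is bounded by Proposition~\ref{prop.small}(3). This is
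the desired contradiction.
\qed

\subsection{Proof of Theorem~\ref{th.isogeny}}
Let $\eps=\eta(I_0)$, where $I_0=\{1-1/e\mid e\ge1\}$, and choose
$b_0\ge7200$ as in Proposition~\ref{prop.large}. We work over~$\C$. Put
$\Delta=\sum_{D\subset Y}(1-1/e_D)D$. By~\eqref{eq.theta} and
Lemma~\ref{lem.Theta}, one has $\Theta\ge(1-\eps)\Delta$.

The surface~$Y$ is of Fano type, so we can run the minimal model program
for $-(K_Y+\Delta)$. The hypotheses of Lemma~\ref{lem.ACC} on $\Theta$
and~$\Delta$ are preserved at each step. The program cannot end with a
Mori fiber space on which the log canonical divisor is relatively ample:
this would contradict Lemma~\ref{lem.ACC} for a general fiber, which
is~$\Cp1$ or a surface of Picard number one. Hence, it ends with a pair
$(Y',\Delta')$ such that $-(K_{Y'}+\Delta')$ is nef, and therefore
semiample. This pair is log canonical by the same lemma.

The group~$G$ is a quotient of $\orb(Y',\Delta')$. By
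Theorem~\ref{th.GLM}, its Fitting subgroup~$V$ has index at most~$7200$.
Since $G$ contains a minimal normal subgroup of~$A$, one has
$|G|\ge|T|>7200$, so $V\ne1$. As in Section~\ref{proof.small}, the
group~$V$ is regular and elementary abelian. Thus, $V=\F_p^r$ with
$p>7200$, $N=p^r$, and $G=V\rtimes G_0$ with $|G_0|\le7200$.

Let $\tilde Y\to Y'$ be the normalization in the Galois closure of~$f$.
The map $\tilde Y/V\dashrightarrow Y$ has degree~$|G_0|$, and the
corresponding base change of~$f$ is birational to
$\tilde Y\to\tilde Y/V$. The divisor $K_{\tilde Y}$ is the pull-back of
$K_{Y'}+\Delta'$, so $\tilde Y$ has Kodaira dimension at most zero. The
fundamental group of its smooth locus is virtually nilpotent, so
$\tilde Y$ does not dominate a curve of genus at least two. We examine
the action of~$V$ on a smooth $V$-minimal model.

Let the Kodaira dimension be zero. A $K3$ or Enriques surface has no
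automorphisms of prime order greater than~$19$. On an abelian
surface~$W$, an automorphism of prime order $p>5$ acts trivially on
$H^1(W;\Z)=\Z^4$, so $V$ acts by translations. A bielliptic surface has a
canonical covering by an abelian surface~$W$, cyclic of degree at
most~$6$. This degree is prime to~$p$, so $V$ lifts to~$W$, where it acts
by translations. In this case we make the further base change to~$W/V$,
and the total degree is at most $6\cdot7200=43200$.

Let the Kodaira dimension be negative. If the model is a del Pezzo
surface with invariant Picard number one, it is~$\Cp2$, since an
automorphism of prime order $p>7$ acts trivially on the Picard group.
Then $V$ lifts to $\mathrm{SL}_3(\C)$ and is diagonalizable, and we take
$W=(\C^*)^2$.

Otherwise, the model is a conic bundle over a curve~$Z$ of genus at most
one. The group~$V$ acts by translations on~$Z^\circ$, where $Z^\circ=Z$
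in genus one and $Z^\circ=\C^*\subset Z$ in genus zero. Write
$V=V_0\times V_1$, where $V_0$ is the kernel of this action, and put
$k=\C(Z)^{V_1}$. By Tsen's theorem, $\C(\tilde Y)^{V_1}=k(t)$. The group
$V_0\subset\mathrm{PGL}_2(k)$ is cyclic of odd order, and $k$ contains all
roots of unity, so $V_0$ is diagonalizable over~$k$. Hence, we can
choose~$t$ so that $V_0$ multiplies it by roots of unity. Then
$\C(\tilde Y)=\C(Z)(t)$, and $V$ acts by translations on
$W=Z^\circ\times\C^*$.

In all cases, $f$ comes from an isogeny. The group~$V$ lies in the
$p$-torsion of a semi-abelian surface, so $r\le4$.
\qed

\subsection{Proof of Theorem~\ref{th.main}}\label{proof.main}
Let $b_0$ be given by Theorem~\ref{th.isogeny}, and let $N_0$ be the bound
of Theorem~\ref{th.bounded} for $b=b_0$. Decompose~$f$ as in
Proposition~\ref{prop.split}. By Lemma~\ref{lem.Theta}, all intermediate
surfaces are of Fano type. A factor with $|T|\le b_0$ has degree at
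most~$N_0$, and every other factor is described by
Theorem~\ref{th.isogeny}.
\qed

\end{document}
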